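\documentclass[11pt,reqno]{article}
\usepackage{amsmath, amssymb, amsthm, a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\p}{\partial}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\Gk}{\kappa}
\newcommand{\Gl}{\lambda}
\newcommand{\Go}{\omega}
\newcommand{\GO}{\Omega}
\newcommand{\Gvf}{\varphi}
\newcommand{\hatna}{\widehat{\nabla}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}

\begin{document}

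\title{Isoperimetric inequalities for the spectrum of the Neumann-Poincar\'e operator in electro-statics and elasto-statics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the ball is extremal for the whole positive spectrum of the electro-static Neumann-Poincar\'e (NP) operator. For Lipschitz domains in dimension $d \ge 3$ and for every $m$, the sum of the $m$ largest nontrivial eigenvalues is at least the corresponding sum for a ball. Equality for a single $m$ forces the domain to be an ellipsoid. It follows that the sphere is the unique minimizer of the Schatten norms of the NP operator, as conjectured by Miyanishi and Suzuki, and that a sharp Hashin-Shtrikman bound holds for polarization tensors of every order. We then turn to the Lam\'e system in two and three dimensions. For all admissible Lam\'e constants, we prove that the ball is the unique minimizer of the top of the nontrivial NP spectrum, and of the spectral radius. In three dimensions the first minimum is $3/10$ whenever Poisson's ratio is non-negative.
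\end{abstract}

\tableofcontents

\section{Introduction}

A transmission problem solved by a single layer potential becomes a resolvent equation for the Neumann-Poincar\'e (NP) operator. The eigenvalues of this operator determine the material contrasts at which a body supports a plasmon, and its spectral radius governs the convergence of the Neumann series. The spectrum depends on the shape of the body but not on its size, and it is known explicitly for very few shapes. For the Laplace equation the theory goes back to Poincar\'e (see \cite{AKMP, KPS}). For the Lam\'e system it was developed by Ando, Ji, Kang, Kim and Yu \cite{AJKKY}, who symmetrized the operator, found the accumulation points of its eigenvalues in the plane, and computed the spectrum of disks and ellipses. The three-dimensional accumulation points were found in \cite{AKM}, and the spectrum of a ball in \cite{DLL}.

This paper shows that the explicit spectra of balls give sharp bounds for all other shapes. We treat all eigenvalue sums for the Laplace equation, and then the extreme part of the spectrum for the Lam\'e system.

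We begin with notation. Throughout, $\GO \subset \Rbb^d$ is a bounded Lipschitz domain with connected boundary, $n$ is its outward unit normal, and $B$ is a ball. The operator $\Lcal$ is either the Laplacian or the Lam\'e operator
$$
\Lcal u = \mu \Delta u + (\Gl+\mu) \nabla \nabla \cdot u, \qquad \mu>0, \quad d\Gl+2\mu>0 .
$$
Accordingly $\p_\nu u$ is the normal derivative or the traction $\Gl (\nabla \cdot u) n + 2\mu (\hatna u) n$, where $\hatna u$ is the symmetric gradient. With $\Gamma$ the standard fundamental solution of $\Lcal$, the NP operator is
\beq
K^*[\Gvf](x) = \mbox{p.v.} \int_{\p\GO} \p_{\nu_x} \Gamma(x-y) \Gvf(y) \, d\sigma(y), \quad x \in \p\GO .
\eeq
It is self-adjoint for the energy inner product on $H^{-1/2}(\p\GO)$. It has the eigenvalue $1/2$ on every domain, and the rest of its spectrum will be called nontrivial.

For the Laplacian, let $\Gk_1(\GO) \ge \Gk_2(\GO) \ge \cdots$ be the max-min values of the nontrivial part of $K^*$. If $d \ge 3$ and $\p\GO$ is smooth, these are the positive eigenvalues other than $1/2$, repeated according to multiplicity. Our main result, Theorem \ref{thm:main}, is that for $d \ge 3$
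\beq\label{intro:main}
\sum_{j=1}^m \Gk_j(\GO) \ge \sum_{j=1}^m \Gk_j(B) \quad \mbox{for every } m \ge 1 .
\eeq
If equality holds for one $m$, then $\GO$ is an ellipsoid. If in addition $\Gk_m(B)=\Gk_{m+1}(B)$, then $\GO$ is a ball. In three dimensions the ball has the eigenvalues $1/(4l+2)$ with multiplicity $2l+1$, so \eqref{intro:main} contains the inequalities
\beq\label{intro:half}
\Gk_1(\GO) + \cdots + \Gk_{N(N+2)}(\GO) \ge \frac N2, \quad N=1,2,\ldots .
\eeq

Miyanishi and Suzuki \cite{MS} made two conjectures for surfaces in $\Rbb^3$: the sphere minimizes $\Gk_1$, and it minimizes the Schatten norms of the NP operator. Colbrook and Sadeghi \cite{CS} recently proved the first conjecture in every dimension, using the polarization tensor and the Hashin-Shtrikman bound. That tensor describes linear fields, which correspond to the range $m \le d$ of \eqref{intro:main}, and we claim nothing new in that range. The second conjecture involves the entire spectrum. It follows from \eqref{intro:main} (Corollary \ref{cor:schatten}).

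Three other results are close to \eqref{intro:half}. On an ellipsoid the $2l+1$ eigenvalues belonging to harmonics of degree $l$ add up to $1/2$ \cite{Martensen, Ritter}. The corresponding sums are stationary at the sphere under arbitrary smooth deformations \cite{AKMU}. Finally, by the Weyl law of Miyanishi \cite{Miyanishi}, the limit $N \to \infty$ of \eqref{intro:half} implies Willmore's inequality for smooth surfaces of genus zero.

For the Lam\'e system, let $k_{\max}(\GO)$ be the largest point of the nontrivial spectrum. We prove in Theorem \ref{thm:elastic} that
\beq\label{intro:elastic}
k_{\max}(\GO) \ge k_{\max}(B) =
\begin{cases}
\displaystyle k_0 := \frac{\mu}{2(\Gl+2\mu)} & \mbox{if } d=2, \\[3mm]
\displaystyle \max \Big\{ \frac{3}{10}, \ \frac{6\mu-\Gl}{10(\Gl+2\mu)} \Big\} & \mbox{if } d=3,
\end{cases}
\eeq
with equality only for balls. The ball is also the unique minimizer of the nontrivial spectral radius. As in \cite{AJKKY}, an inclusion with Lam\'e constants $c(\Gl,\mu)$ supports a plasmon when
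\beq\label{kc}
k(c):= \frac{c+1}{2(c-1)}
\eeq
is an eigenvalue. So every smooth three-dimensional elastic body supports a plasmon at some $c \le -4$. We do not prove an elasto-static version of \eqref{intro:main} for $m>1$.

Let us indicate the ideas. To prove \eqref{intro:main} we bound the trace of $\frac12 I-K^*$ on the harmonic polynomials of degree at most $N$. For $N=1$ this trace does not depend on $\GO$, which is the classical fact that the depolarization factors add up to one. For $N \ge 2$ it does depend on $\GO$. We place the gradients of harmonic polynomials inside the larger space of Clifford-valued polynomials annihilated by the Dirac operator. On the larger space the trace is again independent of $\GO$, and for a ball the added directions contribute nothing. The facts about these polynomials that we use are standard \cite{BDS}, and Clifford algebras have long been used for layer potentials \cite{Mitrea}. In elasticity the extremal modes of the ball are quadratic displacements. Testing with their tractions gives an error of the wrong sign. We test instead with non-symmetric stress fields, in the spirit of the pseudo-stress used in \cite{DKV}.

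\section{The NP operator and the interior energy}

\subsection{Layer potentials}

In this section $d \ge 2$ and the two equations are treated together. Put
$$
E_D(u,v) = \int_D \nabla u \cdot \nabla v \, dx \quad \mbox{or} \quad
E_D(u,v) = \int_D \Gl (\nabla \cdot u)(\nabla \cdot v) + 2\mu \, \hatna u : \hatna v \, dx ,
$$
and $E_D(u)=E_D(u,u)$. Let $\Psi$ be the space of constants in the first case and of rigid motions in the second. Let $\Hcal^*_\Psi$ be the space of real $H^{-1/2}(\p\GO)$ densities that annihilate $\Psi$.

We use the following facts from \cite{KPS}, \cite{DKV} and \cite[Section 2]{AJKKY}. The single layer potential $S[\Gvf] = \Gamma * (\Gvf \, d\sigma)$ satisfies
\beq\label{jump}
\p_\nu S[\Gvf]|_- = \Big(-\frac12 I + K^*\Big)[\Gvf] ,
\eeq
the limit being taken from inside. On $\Hcal^*_\Psi$ the formula
$$
(\Gvf,\psi)_* := -\la \Gvf, S[\psi] \ra = E_{\Rbb^d}(S[\Gvf],S[\psi])
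$$
defines an inner product whose norm $\| \cdot \|_*$ is equivalent to the $H^{-1/2}$ norm. The operator $K^*$ maps $\Hcal^*_\Psi$ into itself and is self-adjoint there. Its spectrum on $\Hcal^*_\Psi$ is the nontrivial spectrum. For the Laplacian we define
\beq\label{maxmin}
\Gk_j(\GO) := \sup_{V \subset \Hcal^*_\Psi, \ \dim V=j} \ \min_{\Gvf \in V, \ \|\Gvf\|_*=1} (K^*[\Gvf],\Gvf)_* .
\eeq

We move $K^*$ to a space of functions in $\GO$. Let
$$
\Vcal := \{ v \in H^1(\GO) : \Lcal v=0 \mbox{ in } \GO \}/\Psi .
$$
By the inequalities of Poincar\'e and Korn, $\Vcal$ is a Hilbert space with inner product $E_\GO$, and $\p_\nu : \Vcal \to \Hcal^*_\Psi$ is an isomorphism. Green's formula reads
\beq\label{green}
\la \p_\nu v, w \ra = E_\GO(v,w), \quad v \in \Vcal, \ w \in H^1(\GO).
\eeq
Define $A: \Vcal \to \Vcal$ by $Av := -S[\p_\nu v]|_\GO$.

\begin{lemma}\label{lem:A}
We have $E_\GO(Av,w) = (\p_\nu v, \p_\nu w)_*$ for $v,w \in \Vcal$. The operator $A$ is positive definite and unitarily equivalent to $\frac12 I - K^*$ on $\Hcal^*_\Psi$.
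\end{lemma}

\begin{proof}
The identity follows from \eqref{green}. It says that $A=T^\dagger T$, where $T=\p_\nu$ and $T^\dagger$ is its Hilbert space adjoint. By \eqref{jump},
\beq\label{intertwine}
TA=\Big(\frac12 I-K^*\Big)T .
\eeq
Since $T$ is invertible, this gives $TT^\dagger=\frac12 I-K^*$. The unitary factor in the polar decomposition of $T$ intertwines $T^\dagger T$ and $TT^\dagger$.
\end{proof}

\subsection{Polynomial densities}

For a polynomial $f$, let $\widehat f$ denote the unitary Fourier transform of $\chi_\GO f$. In integrals over $\xi \in \Rbb^d$ we write $\Go=\xi/|\xi|$. For matrix fields our conventions are $(\nabla u)_{ij}=\p_j u_i$ and $(\nabla \cdot \tau)_i=\sum_j \p_j \tau_{ij}$. Put
$$
\theta := \frac{\Gl+\mu}{\Gl+2\mu} \in (0,1).
$$

\begin{lemma}\label{lem:fourier}
\begin{itemize}
\item[(i)] For the Laplacian, let $\tau$ be a divergence-free polynomial vector field. Then $\tau \cdot n \in \Hcal^*_\Psi$ and
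$$
\| \tau \cdot n \|_*^2 = \int_{\Rbb^d} |\widehat\tau \cdot \Go|^2 \, d\xi .
$$
\item[(ii)] For the Lam\'e system, let $\tau$ be a divergence-free polynomial matrix field such that $\int_\GO \tau \, dx$ is symmetric. Then $\tau n \in \Hcal^*_\Psi$ and
$$
\| \tau n \|_*^2 = \frac1\mu \int_{\Rbb^d} |\widehat\tau \Go|^2 - \theta \, |\Go \cdot \widehat\tau \Go|^2 \, d\xi .
$$
\end{itemize}
\end{lemma}

\begin{proof}
Consider (ii). We have $\la \tau n, w \ra = \int_\GO \tau : \nabla w \, dx$, which vanishes when $\nabla w$ is a constant antisymmetric matrix. So $\tau n \in \Hcal^*_\Psi$. The function $u=S[\tau n]$ has a square integrable gradient and solves $\Lcal u = -\nabla \cdot (\chi_\GO \tau)$ in $\Rbb^d$. Hence the Fourier transform of $\nabla u$ is $b(\xi) \otimes \Go$, where
$$
Q b = -\widehat\tau \Go, \qquad Q = \mu I + (\Gl+\mu) \, \Go \otimes \Go .
$$
By Plancherel's theorem $E_{\Rbb^d}(u) = \int \overline{b} \cdot Q b \, d\xi$. Since $Q^{-1} = \mu^{-1}(I-\theta \, \Go \otimes \Go)$, the formula follows. The proof of (i) is the same, with $b$ scalar and $Q=1$.
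\end{proof}

In the cases of equality we use the Newtonian potential $\Ncal$ of $\GO$, the convolution of $\chi_\GO$ with the fundamental solution of $\Delta$. A classical theorem says that {\it if $\Ncal$ is a quadratic polynomial in $\GO$, then $\GO$ is an ellipsoid}. It is due to Dive \cite{Dive} and Nikliborc \cite{Nikliborc} for $d=3$, and to DiBenedetto and Friedman \cite{DF} in general. For balls we need only the following.

\begin{lemma}\label{lem:ball}
The domain $\GO$ is a ball if $x$ is parallel to $n$ a.e. on $\p\GO$, or if $\nabla^2 \Ncal = I/d$ in $\GO$.
\end{lemma}

\begin{proof}
Let $L_{ij}=x_i\p_j-x_j\p_i$ and $\Gvf_{ij}=x_in_j-x_jn_i$, so that $L_{ij}\chi_\GO=-\Gvf_{ij} \, d\sigma$. In the first case all $\Gvf_{ij}$ vanish, so $\GO$ is invariant under rotations. As $\p\GO$ is connected, $\GO$ is a ball.

In the second case, translate so that $\Ncal=|x|^2/(2d)+\mbox{const}$ in $\GO$. Then the harmonic single layer potential $S[\Gvf_{ij}]=-L_{ij}\Ncal$ vanishes in $\GO$. Since $\Gvf_{ij}$ has mean zero, we get $\|\Gvf_{ij}\|_*=0$, and the first case applies.
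\end{proof}

\section{Eigenvalue sums of the electro-static NP operator}

In this section $\Lcal=\Delta$ and $d \ge 3$. Let $\Ycal_l$ be the space of real homogeneous harmonic polynomials of degree $l$. For $l \ge 1$ its dimension is
$$
h_l = \frac{2l+d-2}{l} \binom{l+d-3}{d-2}.
$$
Let $\Pcal_N \subset \Vcal$ be the space of harmonic polynomials of degree at most $N$, modulo constants. Its dimension is $m_N := h_1+\cdots+h_N$, and $m_0=0$. Let $A_N$ be the compression of $A$ to $\Pcal_N$.

On a ball centered at $0$, the operator $A$ acts on $\Ycal_l$ as multiplication by
$$
a_l := \frac{l}{2l+d-2}.
$$
Therefore $\Gk_j(B)=\frac12-a_l$ for $m_{l-1}<j \le m_l$, and
\beq\label{ballsum}
\sum_{j=1}^{m_N} \Gk_j(B) = \frac{m_N}{2} - \sum_{l=1}^N \binom{l+d-3}{d-2} = \frac{m_N}{2} - \binom{N+d-2}{d-1} .
\eeq

\subsection{A trace inequality}

\begin{prop}\label{prop:trace}
For every $\GO$ and every $N \ge 1$,
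\beq\label{trace}
\tr A_N \le \binom{N+d-2}{d-1}.
\eeq
\end{prop}

\begin{proof}
Let $\Ccal$ be the real Clifford algebra generated by $e_1,\ldots,e_d$ with $e_ie_j+e_je_i=2\delta_{ij}$. We declare the $2^d$ products $e_J=e_{j_1}\cdots e_{j_s}$, $j_1<\cdots<j_s$, to be orthonormal, and identify $\Rbb^d$ with the span of $e_1,\ldots,e_d$.

Multiplication by $e_J$, on either side, permutes the basis up to signs and so is orthogonal. Left multiplication by $e_j$ is also an involution, hence symmetric. It follows that left multiplication by a unit vector $\Go \in \Rbb^d$ is a symmetric involution, and that $\{\Go e_J\}_J$ is an orthonormal basis. Since $e_J^{-1}=\pm e_J$, we obtain
\beq\label{parseval}
\sum_J |\la b e_J, \Go \ra|^2 = \sum_J |\la b, \Go e_J \ra|^2 = |b|^2, \quad b \in \Ccal \otimes \mathbb{C}.
\eeq

Let $D=\sum_j e_j\p_j$, so that $D^2=\Delta$. Let $\Mcal$ be the space of $\Ccal$-valued polynomials $F$ of degree at most $N-1$ with $DF=0$, equipped with the inner product of $L^2(\GO)$. With $D'=\sum_{j<d} e_j\p_j$, the equation $DF=0$ reads $\p_d F=-e_dD'F$. Its polynomial solutions are
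$$
F=\exp(-x_d e_d D') f, \qquad f=F|_{x_d=0},
$$
where $f$ is an arbitrary polynomial in $d-1$ variables, and $\deg F=\deg f$. Thus
\beq\label{dimM}
\dim \Mcal = 2^d \binom{N+d-2}{d-1}.
\eeq

Consider on $\Mcal$ the non-negative quadratic form
$$
q(F) := \int_{\Rbb^d} |\la \widehat F(\xi), \Go \ra|^2 \, d\xi .
$$
By \eqref{parseval} and Plancherel's theorem, $\sum_J q(Fe_J)=\|F\|^2_{L^2(\GO)}$. Since $D$ acts from the left, $F \mapsto Fe_J$ is an orthogonal map of $\Mcal$ onto itself. So if $\{F_i\}$ is an orthonormal basis of $\Mcal$, then so is $\{F_ie_J\}$ for each $J$, and
$$
2^d \tr q = \sum_J \sum_i q(F_ie_J) = \sum_i \|F_i\|^2_{L^2(\GO)} = \dim \Mcal .
$$
By \eqref{dimM}, the trace of $q$ on $\Mcal$ is the right-hand side of \eqref{trace}.

Finally, $Y \mapsto DY=\nabla Y$ is an isometry of $\Pcal_N$ into $\Mcal$. By Lemmas \ref{lem:A} and \ref{lem:fourier},
$$
E_\GO(AY,Y)=\|\nabla Y \cdot n\|_*^2=q(\nabla Y).
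$$
So $\tr A_N$ is the trace of $q$ on a subspace of $\Mcal$. Since $q \ge 0$, this proves \eqref{trace}.
\end{proof}

\subsection{Invariant spaces of polynomials}

For $N=1$ the next statement is the weak Eshelby conjecture for conductivity, proved by Kang and Milton \cite{KM} and by Liu \cite{Liu}. We need it for an arbitrary single $N$, with no hypothesis on the smaller spaces $\Pcal_l$.

\begin{prop}\label{prop:rigid}
Let $N \ge 1$.
\begin{itemize}
\item[(i)] If $A\Pcal_N \subset \Pcal_N$, then $\GO$ is an ellipsoid.
\item[(ii)] If $(A-a_N I)\Pcal_N \subset \Pcal_{N-1}$, then $\GO$ is a ball.
\end{itemize}
\end{prop}

\begin{proof}
The hypotheses are invariant under translations, so we may assume that the closed ball $\{|x| \le \epsilon\}$ lies in $\GO$. Let $U$ be its complement in $\GO$. For $Z \in \Ycal_l$ put $Z^\sharp(x)=|x|^{2-d-2l}Z(x)$, which is harmonic for $x \neq 0$. If $\{Z_{l,i}\}_i$ is a basis of $\Ycal_l$ that is orthonormal on the unit sphere, then
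$$
\Gamma(z-x) = -\sum_{l \ge 0} \sum_i \frac{Z_{l,i}(z) Z_{l,i}^\sharp(x)}{2l+d-2}, \quad |z|<|x| .
$$
Let $Y \in \Ycal_N$ and $|z|<\epsilon$. We separate the contribution of the small ball and apply Green's formula in $U$. This gives
\begin{align}
-S[\p_\nu Y](z) &= a_N Y(z) + \sum_{l,i} \frac{Z_{l,i}(z)}{2l+d-2} \int_U \nabla Y \cdot \nabla Z_{l,i}^\sharp \, dx, \label{AY} \\
\Ncal(z) &= \frac{|z|^2}{2d} + \mbox{const} - \sum_{l,i} \frac{Z_{l,i}(z)}{2l+d-2} \int_U Z_{l,i}^\sharp \, dx . \label{Nz}
\end{align}
Since $2\nabla Y \cdot \nabla Z^\sharp=\Delta(YZ^\sharp)$, it follows from \eqref{AY} that
\beq\label{vanish}
\int_U \Delta (YZ^\sharp) \, dx=0 \quad \mbox{for all } Y \in \Ycal_N, \ Z \in \Ycal_{N+p}.
\eeq
This holds for every $p \ge 1$ in case (i), and for every $p \ge 0$ in case (ii).

Write $x=r\eta$ with $|\eta|=1$. Then $YZ^\sharp=r^{2-d-p}Y(\eta)Z(\eta)$. The span of the products $Y(\eta)Z(\eta)$ is invariant under the orthogonal group, so it is a direct sum of full spaces of spherical harmonics. It contains the product of Gegenbauer polynomials $C_N^{s}(\eta_1)C_{N+p}^{s}(\eta_1)$, where $s=(d-2)/2>0$. By Dougall's linearization formula \cite[Section 6.8]{AAR}, this product is a combination of $C_p^{s}, C_{p+2}^{s}, \ldots, C_{p+2N}^{s}$ with strictly positive coefficients. Hence the span contains $W(\eta)$ for every $W \in \Ycal_{p+2}$. For such $W$,
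$$
\Delta \big( r^{2-d-p}W(\eta) \big) = \big[ p(p+d-2)-(p+2)(p+d) \big] \, r^{-d-p} W(\eta) = -(4p+2d) \, W^\sharp .
$$
So \eqref{vanish} gives $\int_U W^\sharp \, dx=0$ for all $W \in \Ycal_{p+2}$.

In case (i), all terms of \eqref{Nz} with $l \ge 3$ therefore vanish. Thus $\Ncal$ is a quadratic polynomial near $0$, and in all of $\GO$ by analyticity. So $\GO$ is an ellipsoid. In case (ii) the terms with $l=2$ vanish as well, and Lemma \ref{lem:ball} applies.
\end{proof}

\subsection{The isoperimetric inequality}

\begin{theorem}\label{thm:main}
Let $\GO$ be a bounded Lipschitz domain in $\Rbb^d$, $d \ge 3$, with connected boundary. For every $m \ge 1$,
$$
\sum_{j=1}^m \Gk_j(\GO) \ge \sum_{j=1}^m \Gk_j(B).
$$
If equality holds for some $m$, then $\GO$ is an ellipsoid. If it holds for some $m \notin \{m_1,m_2,\ldots\}$, then $\GO$ is a ball.
\end{theorem}

\begin{proof}
Denote the two sides by $s_\GO(m)$ and $s_B(m)$, with $s_\GO(0)=s_B(0)=0$. By Lemma \ref{lem:A}, the $\Gk_j(\GO)$ are the max-min values of $G:=\frac12 I-A$. If $V \subset \Vcal$ has dimension $m$ and $\beta_1 \ge \cdots \ge \beta_m$ are the eigenvalues of the compression $G_V$, then
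\beq\label{kyfan}
\beta_j \le \Gk_j(\GO) \quad (1 \le j \le m), \qquad \mbox{and so} \qquad \tr G_V \le s_\GO(m).
\eeq
Taking $V=\Pcal_N$ and using \eqref{trace} and \eqref{ballsum}, we obtain
\beq\label{chain}
s_\GO(m_N) \ge \tr G_{\Pcal_N} = \frac{m_N}{2}-\tr A_N \ge s_B(m_N).
\eeq
The sequence $s_\GO$ is concave, and $s_B$ is affine on $[m_{N-1},m_N]$. So $s_\GO-s_B$ is concave on this interval and non-negative at its ends. It is therefore non-negative throughout, which proves the inequality.

Suppose that equality holds at $m=m_N$. By \eqref{kyfan} and \eqref{chain}, $\Pcal_N$ maximizes $\tr G_V$ among subspaces of dimension $m_N$. Take an orthonormal basis of $\Pcal_N$, and replace one of its members $v$ by $v\cos t+u\sin t$, where $u$ is a unit vector orthogonal to $\Pcal_N$. The derivative of the trace at $t=0$ is $2E_\GO(Gv,u)$, and it must vanish. So $\Pcal_N$ is invariant, and $\GO$ is an ellipsoid by Proposition \ref{prop:rigid} (i). Moreover, \eqref{kyfan} shows that the eigenvalues of $G$ on $\Pcal_N$ are exactly $\Gk_1(\GO),\ldots,\Gk_{m_N}(\GO)$.

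Suppose now that equality holds at some $m$ with $m_{N-1}<m<m_N$. By concavity it holds on all of $[m_{N-1},m_N]$. Hence $\Gk_j(\GO)=\frac12-a_N$ for $m_{N-1}<j \le m_N$. By the previous paragraph, $\Pcal_{N-1}$ and $\Pcal_N$ are both invariant, and these $\Gk_j(\GO)$ are the eigenvalues of $G$ on the orthogonal complement of $\Pcal_{N-1}$ in $\Pcal_N$. So $A=a_N I$ on that complement, and Proposition \ref{prop:rigid} (ii) shows that $\GO$ is a ball.
\end{proof}

Ellipsoids cannot be removed from the equality statement. Fix $N$ and let $d=3$. On an ellipsoid close enough to a ball, the $m_N$ largest nontrivial eigenvalues are those of the harmonics of degrees $1,\ldots,N$, and their sum is $N/2$ by \cite{Martensen, Ritter}.

\subsection{Schatten norms and polarization tensors}

Since $s_B(m) \to \infty$ and the $\Gk_j(\GO)$ are non-increasing, Theorem \ref{thm:main} implies that $\Gk_j(\GO)>0$ for all $j$.

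\begin{cor}\label{cor:convex}
Let $f$ be a convex, non-decreasing $C^1$ function on $[0,1/2]$ with $f(0)=0$. Then
$$
\sum_{j=1}^\infty f(\Gk_j(\GO)) \ge \sum_{l=1}^\infty h_l \, f\Big( \frac{d-2}{2(2l+d-2)} \Big).
$$
If $f$ is strictly convex and the right-hand side is finite, then equality holds only for balls.
\end{cor}

\begin{proof}
Put $x_j=\Gk_j(\GO)$ and $y_j=\Gk_j(B)$. By convexity,
$$
f(x_j)-f(y_j)=f'(y_j)(x_j-y_j)+r_j, \qquad r_j \ge 0 .
$$
The numbers $f'(y_j)$ are non-negative and non-increasing, and the partial sums of $x_j-y_j$ are non-negative. Summation by parts gives $\sum_{j \le m} (f(x_j)-f(y_j)) \ge r_1$ for every $m$. If $\GO$ is not a ball, then $x_1>y_1$ by Theorem \ref{thm:main}, so $r_1>0$ when $f$ is strictly convex.
\end{proof}

For $f(t)=t^{d-1}$ the right-hand side diverges. So for $d \ge 3$ there is no Lipschitz domain on which $K^*$ belongs to the Schatten class of order $d-1$ on $\Hcal^*_\Psi$, and in particular none on which it has finite rank. Larger powers give the conjecture of Miyanishi and Suzuki, stated here in our normalization.

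\begin{cor}\label{cor:schatten}
Let $d=3$, let $\p\GO$ be of class $C^2$, and let $\sigma_j$ be the singular values of $K^*$ on $L^2(\p\GO)$. For every $p>2$,
$$
\sum_j \sigma_j^p \ge 2^{-p} (1-2^{1-p}) \, \zeta(p-1),
$$
where $\zeta$ is the Riemann zeta function. Equality holds if and only if $\GO$ is a ball.
\end{cor}

\begin{proof}
The operator $K^*$ is compact on $L^2(\p\GO)$ and on $H^{-1/2}(\p\GO)$, with the same non-zero eigenvalues and multiplicities \cite{KPS}. Among them are $1/2$ and all the $\Gk_j(\GO)$. Weyl's inequality between singular values and eigenvalues \cite[Chapter 1]{Simon} and Corollary \ref{cor:convex} give
$$
\sum_j \sigma_j^p \ge 2^{-p}+\sum_{j} \Gk_j(\GO)^p \ge 2^{-p} \sum_{l=0}^\infty (2l+1)^{1-p}.
$$
The last expression is the stated constant. The second inequality is strict unless $\GO$ is a ball. On a sphere $K^*$ is a positive self-adjoint operator on $L^2$, so both inequalities are equalities.
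\end{proof}

Now let $\GO$ have conductivity $c>1$ in a background of conductivity $1$. Its generalized polarization tensors of order at most $N$ \cite{AK}, contracted with harmonic polynomials, define an operator $M_N$ on $\Pcal_N$ by
$$
E_\GO(M_NY,Z) = \big\la (k(c) I-K^*)^{-1}[\p_\nu Y], Z \big\ra, \quad Y,Z \in \Pcal_N .
$$
For $N=1$ the following is the Hashin-Shtrikman bound of Lipton \cite{Lipton}. Its equality case gives the P\'olya-Szeg\H{o} conjecture \cite{KM}.

\begin{cor}
For every $N \ge 1$ and $c>1$,
$$
\tr M_N^{-1} \le \frac{m_N}{c-1}+\binom{N+d-2}{d-1}.
$$
Equality holds for balls, and it can hold only if $\GO$ is an ellipsoid.
\end{cor}

\begin{proof}
Let $H=(c-1)^{-1}I+A$, which is positive definite. By \eqref{intertwine}, $M_N$ is the compression of $H^{-1}$ to $\Pcal_N$. In block form with respect to $\Pcal_N \oplus \Pcal_N^\perp$,
$$
M_N^{-1}=H_{11}-H_{12}H_{22}^{-1}H_{21} \le H_{11}=(c-1)^{-1}I+A_N .
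$$
The traces of the two sides are equal exactly when $H_{21}=0$, that is, when $\Pcal_N$ is invariant. Now apply Propositions \ref{prop:trace} and \ref{prop:rigid}.
\end{proof}

\section{Extreme spectrum of the elasto-static NP operator}

In this section $\Lcal$ is the Lam\'e operator and $d=2,3$. We place the centroid of $\GO$ at the origin. Let $X(\xi)$ be the Fourier transform of the vector field $\chi_\GO(x) x$, and put
$$
J := \int_\GO |x|^2 \, dx = \int_{\Rbb^d} |X|^2 \, d\xi, \qquad
\delta(\GO) := \frac1J \int_{\Rbb^d} |X|^2-|X \cdot \Go|^2 \, d\xi .
$$
The number $\delta(\GO) \ge 0$ is scale invariant. It vanishes exactly when $\chi_\GO x$ is curl-free, that is, when $x$ is parallel to $n$ on $\p\GO$. By Lemma \ref{lem:ball},
\beq\label{deltazero}
\delta(\GO)=0 \quad \mbox{if and only if} \quad \GO \mbox{ is a ball.}
\eeq

\subsection{Test fields}

Let $a(\GO):=\frac12-k_{\max}(\GO)>0$. By Lemma \ref{lem:A} this is the bottom of the spectrum of $A$.

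\begin{lemma}\label{lem:test}
Let $w_i$ be finitely many polynomial vector fields, and let $\tau_i$ be divergence-free matrix fields that are linear in $x$. Suppose that there are constants $P>0$, $W$, $\alpha$, $\beta$ such that, for all $x \in \Rbb^d$ and all unit vectors $\Go$,
\begin{align}
\sum_i \tau_i : \nabla w_i &= P|x|^2, \label{hypP} \\
\sum_i \big( \Gl (\nabla \cdot w_i)^2+2\mu |\hatna w_i|^2 \big) &= W|x|^2, \label{hypW} \\
\sum_i \big( |\tau_i \Go|^2-\theta (\Go \cdot \tau_i \Go)^2 \big) &= \alpha (x \cdot \Go)^2+\beta \big(|x|^2-(x \cdot \Go)^2\big). \label{hypT}
\end{align}
Then
\beq\label{test}
a(\GO) \le \frac{W}{\mu P^2} \big( \alpha-(\alpha-\beta)\delta(\GO) \big).
\eeq
If equality holds, then $\Lcal w_i=0$, and there is $c \neq 0$ such that $\tau_i n=c \, \p_\nu w_i$ on $\p\GO$ for all $i$.
\end{lemma}

\begin{proof}
Since the centroid is $0$, we have $\int_\GO \tau_i \, dx=0$, and Lemma \ref{lem:fourier} (ii) applies. By linearity $\widehat{\tau_i}=\tau_i(X)$. Using \eqref{hypT} for the real and imaginary parts of $X$, we get
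\beq\label{normsum}
\sum_i \|\tau_i n\|_*^2 = \frac{J}{\mu} \big( \alpha-(\alpha-\beta)\delta(\GO) \big).
\eeq
Let $v_i \in \Vcal$ satisfy $\p_\nu v_i=\tau_i n$. By \eqref{green} and \eqref{hypP}, $\sum_i E_\GO(v_i,w_i)=PJ$. The Cauchy-Schwarz inequality and \eqref{hypW} give
\beq\label{CS}
P^2J^2 \le WJ \sum_i E_\GO(v_i).
\eeq
By Lemma \ref{lem:A}, $a(\GO)E_\GO(v_i) \le E_\GO(Av_i,v_i)=\|\tau_i n\|_*^2$. Together with \eqref{normsum} and \eqref{CS}, this proves \eqref{test}.

Equality in \eqref{test} forces equality in \eqref{CS}. Then $v_i-cw_i \in \Psi$ for all $i$, with one constant $c \neq 0$, and the last assertion follows.
\end{proof}

We use two families of fields. Their constants are computed in Appendix \ref{app:fields}.

\medskip
\noindent{\bf Torsional fields} ($d=3$). Let $R$ run through an orthonormal basis of the trace-free symmetric matrices, and put
\beq\label{torsion}
w_R = x \times Rx, \qquad \tau_R=\nabla w_R .
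\eeq
Then
\beq\label{torsionconst}
P=10, \qquad W=5\mu, \qquad \alpha=4, \qquad \alpha-\beta=1+\frac\theta2 .
\eeq

\noindent{\bf Bending fields} ($d=2,3$). Let $b$ run through an orthonormal basis of $\Rbb^d$, and put
\beq\label{bending}
w_b=(b \cdot x)x+\frac{\gamma-1}{2}|x|^2 b, \qquad
\tau_b=(d-1)(b \cdot x)I+x \otimes b-b \otimes x,
\eeq
where $\gamma=-(d\Gl+2\mu)/(\Gl+(d+1)\mu)$. Then
\beq\label{bendingconst}
\begin{gathered}
P=(d-1)(d+2), \qquad W=\frac{\mu(d\Gl+2\mu)P}{\Gl+(d+1)\mu}, \\
\alpha=\frac{(d-1)(\Gl+(d+1)\mu)}{\Gl+2\mu}, \qquad \alpha-\beta=d-2 .
\end{gathered}
\eeq

The matrices $\tau_R$ and $\tau_b$ are not symmetric, and this matters. The physical stress of $w_R$ is a multiple of $\nabla w_R+\nabla w_R^T$. That field gives $\alpha=1$ and $\beta=\frac92-2\theta>\alpha$, so $\delta(\GO)$ would enter \eqref{test} with the wrong sign.

\subsection{The largest eigenvalue and the spectral radius}

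\begin{theorem}\label{thm:elastic}
Let $\GO$ be a bounded Lipschitz domain in $\Rbb^d$, $d=2,3$, with connected boundary, and let $\mu>0$ and $d\Gl+2\mu>0$. Then
$$
k_{\max}(\GO) \ge k_{\max}(B),
$$
with equality if and only if $\GO$ is a ball. In three dimensions we have, more precisely,
\begin{align}
k_{\max}(\GO) &\ge \frac{3}{10}+\frac{2+\theta}{40} \, \delta(\GO), \label{est1} \\
k_{\max}(\GO) &\ge \frac{6\mu-\Gl}{10(\Gl+2\mu)}+\frac{3\Gl+2\mu}{10(\Gl+4\mu)} \, \delta(\GO). \label{est2}
\end{align}
\end{theorem}

\begin{proof}
The value of $k_{\max}(B)$ stated in \eqref{intro:elastic} is verified in Appendix \ref{app:ball}. For $d=3$, Lemma \ref{lem:test} and \eqref{torsionconst} give
$$
a(\GO) \le \frac15-\frac{2+\theta}{40} \, \delta(\GO),
$$
which is \eqref{est1}. With \eqref{bendingconst} the same lemma gives
\beq\label{bendest}
a(\GO) \le \frac{d\Gl+2\mu}{(d+2)(\Gl+2\mu)} \Big( 1-\frac{d-2}{\alpha} \, \delta(\GO) \Big).
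\eeq
For $d=3$ this is \eqref{est2}. In view of \eqref{deltazero}, the theorem follows in three dimensions.

For $d=2$, \eqref{bendest} says that $k_{\max}(\GO) \ge k_0$. Suppose that equality holds. Let $\Sigma_b$ be the stress of $w_b$. By Lemma \ref{lem:test} and linearity in $b$, the field $\tau_b-c\Sigma_b$ is divergence-free and annihilates $n$ a.e. on $\p\GO$, for all $b \in \Rbb^2$. It has the form
$$
\tau_b-c\Sigma_b = c_1(b \cdot x)I+c_2 \, x \otimes b+c_3 \, b \otimes x .
$$
Symmetry of $\Sigma_b$ gives $c_2-c_3=2$, and the divergence condition gives $c_1+c_2+2c_3=0$. At a boundary point, choose for $b$ the unit tangent $t$. Then
$$
c_1(t \cdot x) \, n+c_3(x \cdot n) \, t=0 \quad \mbox{a.e. on } \p\GO .
$$
Since $\int_{\p\GO} x \cdot n \, d\sigma=2|\GO| \neq 0$, we must have $c_3=0$, and then $c_1=-2$. So $t \cdot x=0$ a.e., and $\GO$ is a disk by Lemma \ref{lem:ball}.
\end{proof}

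On a smooth boundary the spectrum consists of eigenvalues and their accumulation points, and the largest accumulation point is $k_0$ \cite{AJKKY, AKM}. In three dimensions $k_{\max}(B)>k_0$. So $k_{\max}(\GO)$ is an isolated eigenvalue for every smooth three-dimensional body, and for every smooth planar domain other than a disk. By \eqref{kc}, the corresponding contrast satisfies $c \le -4$ in three dimensions and $c<-(\Gl+3\mu)/(\Gl+\mu)$ in two.

\begin{theorem}
Under the assumptions of Theorem \ref{thm:elastic}, let $\rho(\GO)$ be the spectral radius of $K^*$ on $\Hcal^*_\Psi$. Then
\beq\label{radius}
\rho(\GO) \ge \rho(B)=\max \Big\{ k_{\max}(B), \ \frac{d\Gl+2\mu}{d(\Gl+2\mu)}-\frac12 \Big\},
\eeq
with equality if and only if $\GO$ is a ball.
\end{theorem}

\begin{proof}
The value of $\rho(B)$ is verified in Appendix \ref{app:ball}. If the first entry of the maximum is the larger one, Theorem \ref{thm:elastic} gives the result.

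Otherwise take $v(x)=x$, for which $\p_\nu v=(d\Gl+2\mu)n$. By Lemmas \ref{lem:A} and \ref{lem:fourier},
$$
E_\GO(v)=d(d\Gl+2\mu)|\GO|, \qquad E_\GO(Av,v)=\frac{(d\Gl+2\mu)^2}{\Gl+2\mu}|\GO| .
$$
Hence $\rho(\GO)+\frac12 \ge \|A\| \ge (d\Gl+2\mu)/(d(\Gl+2\mu))$, which is \eqref{radius}. If equality holds, then $v$ is an eigenvector of $A$ with this eigenvalue. Since $\Lcal \nabla\Ncal=(\Gl+2\mu)\nabla\chi_\GO$, we have
$$
Av=\frac{d\Gl+2\mu}{\Gl+2\mu} \nabla\Ncal .
$$
Comparing symmetric gradients gives $\nabla^2\Ncal=I/d$ in $\GO$, and Lemma \ref{lem:ball} applies.
\end{proof}

\appendix

\section{Extreme elasto-static spectrum of disks and balls}\label{app:ball}

On a disk the nontrivial spectrum consists of $\pm k_0$ and $-\Gl/(2(\Gl+2\mu))$ \cite[Section 3.3]{AJKKY}. Since $\Gl>-\mu$, the largest of these is $k_0$. This gives the values in \eqref{intro:elastic} and \eqref{radius} for $d=2$.

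On a ball in $\Rbb^3$, Deng, Li and Liu \cite{DLL} found a complete system of eigenfunctions, with eigenvalues
$$
\frac{3}{4l+2}, \qquad \frac{3\Gl-2\mu(2l^2-2l-3)}{2(\Gl+2\mu)(4l^2-1)}, \qquad \frac{-3\Gl+2\mu(2l^2+2l-3)}{2(\Gl+2\mu)(4l^2-1)}, \qquad l \ge 1 .
$$
The first two families give the trivial eigenvalue $1/2$ when $l=1$. Put $t=\Gl/(\Gl+2\mu) \in (-\frac12,1)$, so that $k_0=(1-t)/4$. The eigenvalues of $A$ are then
$$
p_l=\frac{l-1}{2l+1}, \quad q_l=\frac{(l-1)(3l+2-tl)}{4l^2-1} \quad (l \ge 2), \qquad
r_l=\frac{l^2-l+1+t \, l(l+1)}{4l^2-1} \quad (l \ge 1).
$$

We have $p_l \ge p_2=1/5$ and $q_l \ge 2(l^2-1)/(4l^2-1) \ge 2/5$. The difference $r_l-r_2$ is affine in $t$. Its values at $t=0$ and $t=-1/2$ are
$$
\frac{(l-2)(l-3)}{5(4l^2-1)} \ge 0 \qquad \mbox{and} \qquad \frac{(l-1)(l-2)}{2(4l^2-1)} \ge 0 .
$$
So $r_l \ge r_2=(1+2t)/5$ for $t \le 0$. Since $r_l$ increases with $t$, we also have $r_l \ge 1/5$ for $t \ge 0$. Thus $a(B)=\min\{1/5,(1+2t)/5\}$, which is \eqref{intro:elastic}. In particular $k_{\max}(B)>k_0$.

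At the other end, $p_l<1/2$ and $r_l \le 3/5$ for $l \ge 2$. Also $q_l \le (3-t)/4=\frac12+k_0$, since this is equivalent to $8(l-1) \le (3-t)(4l-1)$. All of these numbers are below $\frac12+k_{\max}(B)$. The remaining eigenvalue is $r_1=(3\Gl+2\mu)/(3(\Gl+2\mu))$. This gives the value of $\rho(B)$ in \eqref{radius}.

\section{Computations for the test fields}\label{app:fields}

\subsection{Torsional fields}

Since $R$ is symmetric, $\Delta w_R=2\sum_j e_j \times Re_j=0$. So $\tau_R$ is divergence-free. We have
$$
\tau_R \Go=\Go \times Rx+x \times R\Go .
$$
For any matrix $M$, the sum $\sum_R (R:M)^2$ is the squared norm of the trace-free symmetric part of $M$. In particular, the sums \eqref{hypP}--\eqref{hypT} do not depend on the basis, and they are invariant under simultaneous rotations of $x$ and $\Go$.

Take $\Go=e_3$ and $x=(x_1,0,x_3)$. Then
$$
\tau_R\Go=\big(-x_1R_{12}-2x_3R_{23}, \ \ x_1(R_{11}-R_{33})+2x_3R_{13}, \ \ x_1R_{23}\big).
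$$
Summed over $R$, the squares of the three components are $\frac12x_1^2+2x_3^2$, $2x_1^2+2x_3^2$ and $\frac12x_1^2$. Hence $\alpha=4$ and $\beta=3-\theta/2$. We also obtain $\sum_R|\tau_R\Go|^2=3|x|^2+(x \cdot \Go)^2$. Adding this over $\Go=e_1,e_2,e_3$ gives $P=10$.

At $x=e_3$,
$$
\hatna w_R=\frac12
\begin{bmatrix}
-2R_{12} & R_{11}-R_{22} & -R_{23} \\
R_{11}-R_{22} & 2R_{12} & R_{13} \\
-R_{23} & R_{13} & 0
\end{bmatrix}.
$$
So $\nabla \cdot w_R=0$ and $\sum_R|\hatna w_R|^2=\frac52|x|^2$, which gives $W=5\mu$. This proves \eqref{torsionconst}.

\subsection{Bending fields}

The divergences of $(b \cdot x)I$, $x \otimes b$ and $b \otimes x$ are $b$, $b$ and $d \, b$. So $\tau_b$ is divergence-free. From
$$
\nabla w_b=(b \cdot x)I+x \otimes b+(\gamma-1) \, b \otimes x
$$
we get, for $|b|=1$,
\begin{align*}
\nabla \cdot w_b &= (d+\gamma)(b \cdot x), \\
\tau_b:\nabla w_b &= (d-1)(d+\gamma)(b \cdot x)^2+(2-\gamma)\big(|x|^2-(b \cdot x)^2\big), \\
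|\hatna w_b|^2 &= (d+2\gamma)(b \cdot x)^2+\frac{\gamma^2}{2}\big(|x|^2+(b \cdot x)^2\big).
\end{align*}
Summation over $b$ gives $P=(d-1)(d+2)$ and
$$
W=\big(\Gl+(d+1)\mu\big)\gamma^2+2(d\Gl+2\mu)\gamma+d(d\Gl+2\mu).
$$
Our choice of $\gamma$ minimizes this expression, and the minimum is the value in \eqref{bendingconst}.

Finally,
$$
\tau_b\Go=(d-1)(b \cdot x)\Go+\big[(b \cdot \Go)x-(x \cdot \Go)b\big],
$$
and the bracket is orthogonal to $\Go$. So the left-hand side of \eqref{hypT} equals
$$
(1-\theta)(d-1)^2|x|^2+(d-1)(x \cdot \Go)^2+\big(|x|^2-(x \cdot \Go)^2\big).
$$
Since $1-\theta=\mu/(\Gl+2\mu)$, this gives the values of $\alpha$ and $\alpha-\beta$ in \eqref{bendingconst}.

\begin{thebibliography}{99}

\bibitem{AK} H. Ammari and H. Kang, {\it Polarization and Moment Tensors}, Applied Mathematical Sciences 162, Springer, 2007.

\bibitem{AJKKY} K. Ando, Y.-G. Ji, H. Kang, K. Kim and S. Yu, Spectral properties of the Neumann-Poincar\'e operator and cloaking by anomalous localized resonance for the elasto-static system, European J. Appl. Math. 29 (2018), 189--225; arXiv:1510.00989.

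\bibitem{AKM} K. Ando, H. Kang and Y. Miyanishi, Elastic Neumann-Poincar\'e operators on three dimensional smooth domains: polynomial compactness and spectral structure, Int. Math. Res. Not. (2019), 3883--3900.

\bibitem{AKMP} K. Ando, H. Kang, Y. Miyanishi and M. Putinar, Spectral analysis of Neumann-Poincar\'e operator, arXiv:2003.14387.

\bibitem{AKMU} K. Ando, H. Kang, Y. Miyanishi and E. Ushikoshi, The first Hadamard variation of Neumann-Poincar\'e eigenvalues on the sphere, Proc. Amer. Math. Soc. 147 (2019), 1073--1080.

\bibitem{AAR} G. E. Andrews, R. Askey and R. Roy, {\it Special Functions}, Cambridge University Press, 1999.

\bibitem{BDS} F. Brackx, R. Delanghe and F. Sommen, {\it Clifford Analysis}, Pitman, 1982.

\bibitem{CS} M. J. Colbrook and S. Sadeghi, A sharp isoperimetric inequality for the Neumann-Poincar\'e operator in every dimension, arXiv:2608.20466.

\bibitem{DKV} B. E. J. Dahlberg, C. E. Kenig and G. C. Verchota, Boundary value problems for the systems of elastostatics in Lipschitz domains, Duke Math. J. 57 (1988), 795--818.

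\bibitem{DLL} Y. Deng, H. Li and H. Liu, On spectral properties of Neumann-Poincar\'e operator and plasmonic resonances in 3D elastostatics, J. Spectr. Theory 9 (2019), 767--789.

\bibitem{DF} E. DiBenedetto and A. Friedman, Bubble growth in porous media, Indiana Univ. Math. J. 35 (1986), 573--606.

\bibitem{Dive} P. Dive, Attraction des ellipso\"{\i}des homog\`enes et r\'eciproques d'un th\'eor\`eme de Newton, Bull. Soc. Math. France 59 (1931), 128--140.

\bibitem{KM} H. Kang and G. W. Milton, Solutions to the P\'olya-Szeg\H{o} conjecture and the weak Eshelby conjecture, Arch. Ration. Mech. Anal. 188 (2008), 93--116.

\bibitem{KPS} D. Khavinson, M. Putinar and H. S. Shapiro, Poincar\'e's variational problem in potential theory, Arch. Ration. Mech. Anal. 185 (2007), 143--184.

\bibitem{Lipton} R. Lipton, Inequalities for electric and elastic polarization tensors with applications to random composites, J. Mech. Phys. Solids 41 (1993), 809--833.

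\bibitem{Liu} L. P. Liu, Solutions to the Eshelby conjectures, Proc. R. Soc. A 464 (2008), 573--594.

\bibitem{Martensen} E. Martensen, A spectral property of the electrostatic integral operator, J. Math. Anal. Appl. 238 (1999), 551--557.

\bibitem{Mitrea} M. Mitrea, {\it Clifford Wavelets, Singular Integrals, and Hardy Spaces}, Lecture Notes in Mathematics 1575, Springer, 1994.

\bibitem{Miyanishi} Y. Miyanishi, Weyl's law for the eigenvalues of the Neumann-Poincar\'e operators in three dimensions: Willmore energy and surface geometry, Adv. Math. 406 (2022), 108547.

\bibitem{MS} Y. Miyanishi and T. Suzuki, Eigenvalues and eigenfunctions of double layer potentials, Trans. Amer. Math. Soc. 369 (2017), 8037--8059.

\bibitem{Nikliborc} W. Nikliborc, Eine Bemerkung \"uber die Volumpotentiale, Math. Z. 35 (1932), 625--631.

\bibitem{Ritter} S. Ritter, A sum-property of the eigenvalues of the electrostatic integral operator, J. Math. Anal. Appl. 196 (1995), 120--134.

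\bibitem{Simon} B. Simon, {\it Trace Ideals and Their Applications}, 2nd ed., American Mathematical Society, 2005.

\end{thebibliography}

\end{document}
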